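\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\sm}{\mathrm{sm}}
\newcommand{\GG}{\mathcal{G}}

\title{Exotic symplectic tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

A symplectic form on the torus $T^{2n}=\R^{2n}/\Z^{2n}$ is called \emph{linear} if its coefficients are constant. Two long-standing uniqueness questions concern these forms; see \cite[Chapter 14]{ms}, \cite{salamon} and \cite{ht} for background. Is every symplectic form on the torus diffeomorphic to a linear one? And is a symplectic automorphism of a linear torus determined, up to symplectic isotopy, by its smooth isotopy class? For $n=1$ both answers are positive, by Moser's argument. In this paper we show that both are negative in high dimensions.

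{\bf (a) Non-linear symplectic forms.} \emph{For $n=24$, and for every sufficiently large odd $n$, the torus $T^{2n}$ with its usual smooth structure carries a symplectic form which is cohomologous to the standard one, but is not diffeomorphic to any linear form.} The precise range, which contains infinitely many even $n$ as well, is given in Theorem \ref{th:forms}. These forms are not K\"ahler for any complex structure, although their universal cover is the standard symplectic $\R^{2n}$.

To my knowledge no non-linear symplectic torus was known in any dimension, even if one allows an exotic smooth structure (that possibility is discussed in \cite{ht}). The closest result is due to Lou and Zhang \cite{lz}, who found infinitely many cohomologous, pairwise non-isotopic symplectic forms on $T^4$. Their forms are all diffeomorphic to linear ones.

{\bf (b) The symplectic isotopy problem.} \emph{For $N=23$, and for every sufficiently large $N$, the standard symplectic torus $T^{2N}$ has an automorphism which is isotopic to the identity smoothly, but not symplectically} (Theorem \ref{th:isotopy}).

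The classical examples of this phenomenon are squares of Dehn twists along Lagrangian two-spheres. Seidel \cite{seidel} used graded Floer cohomology to show that they have infinite order on suitable $K3$ and Enriques surfaces. Dehn twists are not available here, since a Lagrangian sphere in a linear torus of dimension $\geq 4$ would lift to an exact Lagrangian submanifold of Euclidean space.

The proofs use no holomorphic curves, and rest on an alternative. For a suitable prime $p$ we construct a loop $a$ of compactly supported symplectic automorphisms of $\R^{2n-4}$, together with a null-homotopy of its $p$-fold iterate. The derivative of $a$ alone is null-homotopic, but the derivative of the pair is a nonzero element of $\pi_{2n-2}(U(n-1))/p$. The loop gives rise to a smoothly trivial automorphism $\phi$ of the torus. If $\phi$ is symplectically isotopic to the identity, then its lift to a $p$-fold cover is so in two different ways. The difference yields a second automorphism $c$, which is detected by its derivative and can be made smoothly trivial. Hence one of $\phi$ and $c$ is exotic, and using it to modify a deck transformation gives the form in (a). The argument does not tell us which of the two cases occurs.

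Several ingredients are borrowed. Cutting off a Hamiltonian loop is the construction of \cite[Section 4]{seidel}, where it is applied to circle actions. The use of cotangent lifts of exotic families of diffeomorphisms follows Dimitroglou Rizell and Evans \cite{de}, as does the suspension in section \ref{subsec:suspension}. Symplectic versions of Gromoll's maps, which trade parameters for dimensions, appear in the work of Casals, Keating and Smith \cite{cks}. Transporting torsion phenomena into diffeomorphism groups by means of Morlet's theorem is the method of Crowley, Schick and Steimle \cite{css}. The commutator in section \ref{subsec:commutator} is modelled on Milnor's plumbing pairing.

{\em Notation and conventions.} The standard symplectic form on $\R^{2n}$ and on its quotients is $\omega_0$. We write $\Aut(X)$ for the group of symplectic automorphisms of $X$; isotopies in this group are subject to no condition at infinity. The compactly supported groups are $\Aut_c(X)$ and $\Diff_c(X)$. A \emph{family} in one of these is a based map from a finite complex $B$, with all supports in a fixed compact set. Loops and paths are tacitly made smooth, and constant near their endpoints. For $X\subset\R^{2k}$ open, the derivative of a family $\psi$ in $\Aut_c(X)$ is a based map
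\[
D\psi: B\wedge X^+\longrightarrow \Sp(2k)\simeq U(k),
\]
where $X^+$ is the one-point compactification. Finally, $P^k=S^{k-1}\cup_p e^k$ is the Moore space for the prime $p$. If $W$ is a connected topological group, $k\geq 3$, and $\pi_{k-1}(W)$ has no $p$-torsion, then the pinch map $P^k\to S^k$ identifies $[P^k,W]$ with $\pi_k(W)/p$.

\section{Basic constructions}

\subsection{Suspension\label{subsec:suspension}}

Let $a=(a_y)$, $y\in S^1=\R/\Z$, be a loop in $\Aut_c(\R^{2k})$, $k\geq1$. Let $\lambda$ be a primitive of $\omega_0$ and set $A(z,y)=a_y(z)$. There are unique compactly supported functions $f,K$ on $\R^{2k}\times S^1$ such that $A^*\lambda=\lambda+df-K\,dy$. The diffeomorphism
\[
a^\sharp(z,y,\theta)=(a_y(z),\,y,\,\theta+K(z,y))
\]
of $\R^{2k}\times S^1\times\R$ changes $\lambda+\theta\,dy$ by $df$, so it is symplectic. It commutes with translations in $\theta$. Since $a_y=\id$ for $y$ near $0$, we can also regard $y$ as a real variable, with $a_y=\id$ outside $(0,1)$. We note two properties.

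\begin{itemize}
\item[(S1)] Scaling $K$ to zero gives a smooth isotopy from $a^\sharp$ to $a^\flat\times\id$, where $a^\flat(z,y)=(a_y(z),y)$.
\item[(S2)] $Da^\sharp$ fixes the vector $\partial_\theta$. The stabilizer of that vector in $\Sp(2k+2)$ deformation retracts onto $\Sp(2k)$, and this gives a homotopy from $Da^\sharp(z,y,\theta)$ to $Da_y(z)\oplus 1$ which is natural in $a$.
\end{itemize}

\subsection{Cutting off a Hamiltonian loop\label{subsec:cutoff}}

Let $X=Y\times\R$ be a symplectic manifold, and $r$ the coordinate on $\R$. Let $(\gamma_t)_{0\leq t\leq1}$ be a loop in $\Aut(X)$ based at the identity, generated by a Hamiltonian $H_t$ with support in $C\times\R$ for some compact $C\subset Y$. Choose a function $\rho$ with $\rho(r)=0$ for $r\leq0$ and $\rho(r)=1$ for $r\geq1$, and let $\Gamma_t$ be the flow of $\rho(r)H_t$.

The trajectories of $\gamma$ which meet $C\times[0,1]$ fill out a compact set, contained in $\{r<R\}$ for some $R>1$. A trajectory of $\Gamma$ is stationary, or is a trajectory of $\gamma$, or stays in that compact set. Hence $\Gamma_t$ is defined for all $t$. It is the identity on $\{r\leq0\}$, and agrees with $\gamma_t$ near $\{r\geq R\}$. In particular
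\[
\chi(\gamma)=\Gamma_1\in\Aut_c(X).
\]
This construction works equally well in families.

\begin{lemma}\label{th:square}
The maps $(y,r)\mapsto D\chi(\gamma)(y,r)$, $0\leq r\leq R$, and $(y,t)\mapsto D\gamma_t(y,R)$, taken in a fixed symplectic trivialization of $TX$, are homotopic as based loops of compactly supported maps on $Y$. The homotopy is natural in families.
\end{lemma}

\proof The map $(y,r,t)\mapsto D\Gamma_t(y,r)$ on $Y\times[0,R]\times[0,1]$ is constant on the faces $r=0$ and $t=0$. The remaining two faces are the loops in question. \qed

\begin{lemma}\label{th:trade}
For every family $\psi:\Sigma^2B\to\Aut_c(\R^{2k})$ there is a family $\psi':B\to\Aut_c(\R^{2k+2})$ such that $D\psi'$ and $D\psi\oplus1$ are homotopic as maps $\Sigma^{2k+2}B\to U(k+1)$, up to the order of the suspension coordinates.
\end{lemma}

\proof Call the two suspension parameters $y$ and $t$. Applying $\sharp$ with respect to $y$ gives, for each point of $B$, a loop $\gamma_t$ in $\Aut(\R^{2k}\times\R\times\R)$. Its generating vector field is independent of $\theta$, preserves $y$, and has compact support in $(z,y)$. It therefore has a Hamiltonian which is a compactly supported function of $(z,y)$. Put $\psi'=\chi(\gamma)$, cutting off in the variable $\theta$, and apply Lemma \ref{th:square} and (S2). \qed

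\subsection{The reduced derivative\label{subsec:reduced}}

In the presence of a periodic direction, the derivative of a symplectic automorphism can be reduced from $U(n)$ to $U(n-1)$. Let $e\in\R^{2n}$ be the last basis vector. Let $F$ be the space of pairs consisting of $A\in\Sp(2n)$ and a path $[0,\infty]\to\R^{2n}\setminus\{0\}$ from $Ae$ to $e$. This is the homotopy fibre of the fibration $A\mapsto Ae$. Hence the inclusion $\Sp(2n-2)\subset F$, given by constant paths, is a homotopy equivalence:
\[
F\simeq U(n-1).
\]
Let $X$ be a quotient of $\R^{2n}$ by a discrete group of translations which contains $e$. Let $\phi\in\Aut(X)$ be homotopic to the identity, and let $\tilde\phi$ be a lift to $\R^{2n}$. Define $\delta\phi:X\to F$ by
\[
\delta\phi(x)=\Big(D\phi(x),\; t\mapsto\frac{\tilde\phi(x+te)-\tilde\phi(x)}{t}\Big).
\]
The path avoids zero since $\tilde\phi$ is injective. It ends at $e$ since $\tilde\phi(x+te)-te$ is periodic in $t$. The map $\delta\phi$ varies continuously under isotopies of $\phi$, and is unchanged if $\phi$ is followed by a translation. Its value at $x$ depends only on the germ of $\phi$ along the circle $x+\R e$. Therefore Lemma \ref{th:square} holds for $\delta$ in place of $D$, with the same proof, provided that $e$ is tangent to $Y$.

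If $X=X'\times T^2$ and $\phi=\phi'\times\id$, then $\delta\phi=D\phi'$. Accordingly, in dimension $2n-2$ we simply write $\delta\phi'=D\phi'$.

\subsection{From automorphisms to forms}

\begin{lemma}\label{th:quotient}
Let $Z\to T^{2n}$ be the infinite cyclic cover on which one of the coordinates, $r$, becomes real-valued. Let $(\phi_t)$ be a smooth isotopy from the identity to a symplectic automorphism $\phi$ of $(T^{2n},\omega_0)$. Assume that the lifted isotopy changes $r$ by less than $1$, and that every loop sweeps out zero symplectic area. If the lift of $\phi$ is not isotopic to the identity in $\Aut(Z)$, then $T^{2n}$ has a symplectic form which is cohomologous to $\omega_0$ and not diffeomorphic to a linear form.
\end{lemma}

\proof Denote the lifted isotopy again by $\phi_t$, and let $\tau$ be the translation $r\mapsto r+1$. The diffeomorphism $\phi_t\tau$ increases $r$ by an amount which lies between two positive constants. Hence it generates a free, proper and cocompact action of $\Z$. The quotients $M_t$ form a smooth fibre bundle over $[0,1]$, so the symplectic manifold $M_1$ is diffeomorphic to $M_0=T^{2n}$. Its periods differ from those of $\omega_0$ by areas swept out by loops, and these vanish.

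Suppose that $M_1$ is symplectically isomorphic to a linear torus. Every deck transformation of a cover of a linear torus is a translation, hence symplectically isotopic to the identity. So $\phi_1\tau$, and with it $\phi_1$, is isotopic to the identity in $\Aut(Z)$. This contradicts the assumption. \qed

\section{A family of automorphisms of Euclidean space\label{sec:local}}

In this section and the next we fix a prime $p$ and an integer $n$ with
\begin{equation}\label{eq:range}
p\equiv7 \bmod 8,\qquad p+1\leq n\leq(3p-7)/2.
\end{equation}
This forces $p\geq23$. Put
\[
m=p-3,\qquad i=(p+1)/2,\qquad j=n-i,\qquad w=2j-m.
\]
Then $m$ and $w$ are even, $i\leq j\leq m-1$, $w\geq4$, and $2m+w=2n-4$. We will use Serre's theorem that for odd $k\geq 3$,
\begin{equation}\label{eq:serre}
\pi_q(S^k)\text{ is finite of order prime to $p$, if }k<q<k+2p-3.
\end{equation}

\subsection{Diffeomorphisms}

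\begin{lemma}\label{th:g}
There is a family $g:P^3\to\Diff_c(\R^m)$ whose derivative
\[
Dg:P^p=\Sigma^mP^3\longrightarrow GL(m,\R)\simeq O(m)
\]
has nonzero image in $[P^p,U]=\pi_p(U)/p\cong\Z/p$.
\end{lemma}

\proof Consider the fibration $\Top/O\to G/O\to G/\Top$. The stable stem $\pi_p^s$ has order prime to $p$, so there is a class $x\in\pi_{p+1}(G/O)$ whose image in $\pi_{p+1}(BO)=\Z$ is prime to $p$. The cokernel of $\pi_{p+1}(G/O)\to\pi_{p+1}(G/\Top)=\Z$ is the Kervaire--Milnor group $bP_{p+1}$. Up to a power of two,
\begin{equation}\label{eq:bp}
|bP_{4k}|=(2^{2k-1}-1)\cdot\mathrm{numerator}(|B_{2k}|/4k),
\end{equation}
where the $B_{2k}$ are the Bernoulli numbers \cite{km}. Since $2$ is a square modulo $p$, the prime $p$ divides $2^{(p-1)/2}-1$, hence $|bP_{p+1}|$. Thus the image of $x$ in $\pi_{p+1}(G/\Top)$ is divisible by $p$. It follows that the composite of $x$ with the pinch map lifts to a map $P^{p+1}\to\Top/O$, which is essential in $BO$.

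Next we lift this map to $\Top(m)/O(m)$. By smoothing theory \cite{bl}, \cite[Essay V]{ks},
\[
\pi_q\big(\Top(k+1)/O(k+1),\,\Top(k)/O(k)\big)\cong\pi_{q-k-2}\,C(D^k)
\]
for $k\geq5$, where $C$ denotes the space of smooth concordances and groups of negative degree are zero. For $k\geq m\geq20$ the groups $\pi_0,\pi_1,\pi_2$ of $C(D^k)$ are in the stable range \cite{igusa}, and they are $0,\Z/2,0$ \cite{wjr,rognes,bm}. So the relative homotopy groups of $(\Top/O,\Top(m)/O(m))$ are finite $2$-groups in degrees $\leq m+4=p+1$, and the obstructions to lifting vanish.

Morlet's equivalence $\Diff_c(\R^m)\simeq\Omega^{m+1}(\Top(m)/O(m))$ turns the lift into a family $g$ over $P^3$. Under this equivalence, taking derivatives corresponds up to sign to the map $\Top(m)/O(m)\to BO(m)$; see \cite{bl} and \cite[Section 2]{css}. Hence $Dg$ is nonzero in $\pi_p(O)/p$. Finally, $\pi_p(O)\to\pi_p(U)$ is an isomorphism because $p\equiv 7 \bmod 8$. \qed

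\subsection{Isotropic spheres}

Let $X=\{(x,v)\in T^*\R^m\mid v\neq0\}\subset\R^{2m}$, and let $S=\{0\}\times S^{m-1}\subset X$, which is an isotropic sphere. In the coordinates $(x,\log|v|,v/|v|)$ we have $X=\R^{m+1}\times S$. Let $\zeta$ be the composite
\[
\zeta:P^2\wedge X^+\longrightarrow P^2\wedge S^{m+1}=P^p\xrightarrow{\;Dg\;}O(m)\subset U(m),
\]
in which the first map forgets the coordinate in $S$.

\begin{lemma}\label{th:psi}
There is a family $\psi:P^2\to\Aut_c(X)$ with $D\psi\simeq\zeta$. It can be chosen with support in any given neighbourhood of $S$.
\end{lemma}

\proof Regard $g$ as a family of loops $(g_{s,t})$, $s\in P^2$. Their cotangent lifts are loops in $\Aut(X)$, generated by Hamiltonians which are linear in $v$ and have compact support in $x$. Cut these off in the variable $r=\log|v|$, and let $\psi_s$ be the result. The derivative of a cotangent lift is block triangular, with diagonal blocks $Dg$ and its inverse transpose. After scaling the remaining block to zero, Lemma \ref{th:square} gives $D\psi\simeq\zeta$.

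Exchanging the roles of $x$ and $v$ identifies $X$ with $T^*(S\times\R)=T^*S\times\R^2$. Multiplication by $\epsilon^2$ in the fibres of $T^*S$, and by $\epsilon$ in $\R^2$, is conformally symplectic. Conjugation by these maps deforms $\psi$ to a family supported as close to $S$ as we wish. \qed

Since $j\leq m$, we have $\pi_{2j-1}(U(m))=\Z$. We regard elements of this group as maps on $S^w\times S$, by collapsing onto the top cell, which has dimension $w+m-1=2j-1$.

\begin{lemma}\label{th:iota}
There are a tubular neighbourhood $V\subset X$ of $S$, and symplectic embeddings $\iota_y:V\to\R^{2m}$ parametrized by $y\in S^w$, with the following properties. At the base point, $\iota_y$ is the inclusion. The derivative $D\iota:S^w\times S\to U(m)$ is homotopic to a class $\xi\in\pi_{2j-1}(U(m))$ which is prime to $p$.
\end{lemma}

\proof Any $\xi$ determines a family of isotropic monomorphisms $\xi(y,v)|T_vS$. We may assume that $\xi=1$ outside a small ball in $S^w\times S$. These monomorphisms can then be deformed to the inclusion through real monomorphisms, provided that the image of $\xi$ in $\pi_{2j-1}$ of the Stiefel manifold $SO(2m)/SO(m+1)$ vanishes. That manifold is simply connected and, as $m$ is even, its reduced homology with coefficients in $\Z[1/2]$ vanishes below degree $2m-1$. Its homotopy group in degree $2j-1\leq 2m-3$ is therefore a finite $2$-group. We take $\xi$ to be a sufficiently large power of two times a generator.

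The sphere $S$ is subcritical. By Gromov's parametric $h$-principle for subcritical isotropic embeddings \cite[Section 12.4]{em}, there is a based family of isotropic embeddings $S\to\R^{2m}$ whose differentials are homotopic to $\xi|TS$ through isotropic monomorphisms. Their symplectic normal bundles have rank two. They are trivial over $S^w\times S$, compatibly with the given trivialization at the base point, because $H^1$ and $H^2$ of $S$ and of $S^w\times S$ vanish. The isotropic neighbourhood theorem, with parameters, now provides $\iota_y$.

The group of linear symplectic maps which fix $T_vS$ pointwise is homotopy equivalent to $U(1)$. Since $H^1(S^w\times S)=0$, the homotopy between $D\iota|TS$ and $\xi|TS$ implies that $D\iota\simeq\xi$. \qed

\subsection{The commutator\label{subsec:commutator}}

Take $\psi$ with support in $V$, and extend $\psi_s$ and $\iota_y\psi_s\iota_y^{-1}$ by the identity to $\R^{2m}$. The formula
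\[
b_{y,s}=(\iota_y\psi_s\iota_y^{-1})\circ\psi_s^{-1}
\]
defines a family $b:S^w\wedge P^2\to\Aut_c(\R^{2m})$.

\begin{prop}\label{th:commutator}
The derivative $Db:P^{2n-2}\to U(m)\subset U(n-1)$ is not null-homotopic.
\end{prop}

\proof We calculate in the group of homotopy classes of maps from
\[
Q=S^w_+\wedge P^2\wedge S^{2m}\simeq P^{2m+2}\vee P^{2n-2}
\]
to $U(n-1)$, which contains $[P^{2n-2},U(n-1)]$ as a direct summand. Compactly supported maps of $\R^{2m}$ are linearly homotopic to the identity, so by the chain rule the class of the derivative is additive under composition of families. Let $\kappa:Q\to S^w_+\wedge P^2\wedge V^+$ be the collapse map defined by the embeddings $\iota_y$. The derivative of $\iota_y\psi_s\iota_y^{-1}$ is the pullback by $\kappa$ of
\begin{equation}\label{eq:chain}
(y,s,z)\longmapsto D\iota_y(\psi_s(z))\cdot D\psi_s(z)\cdot D\iota_y(z)^{-1}.
\end{equation}
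We identify $V^+$ with $X^+$ up to homotopy. Let $\pi:V\to S$ be the projection. Then we may replace $D\psi$ by $\zeta$, and $D\iota_y$ by $\xi(y,\pi(\cdot))$.

The maps $\pi\circ\psi_s$ are homotopic to $\pi$, as a based family and with compact support. Indeed, the obstructions lie in the groups $\tilde H^q(P^2\wedge V^+;\pi_q(S^{m-1}))$. These vanish by \eqref{eq:serre}, since $P^2\wedge V^+\simeq P^{m+3}\vee P^{2m+2}$ and $2m+2<(m-1)+2p-3$. Hence \eqref{eq:chain} is homotopic to
\[
\xi\zeta\xi^{-1}=[\xi,\zeta]\cdot\zeta.
\]
By Lemma \ref{th:g}, the map $Dg:P^p\to U(n-1)$ is homotopic to the pinch map followed by a class $\eta\in\pi_{2i-1}(U(n-1))=\Z$ which is prime to $p$ (recall that $2i-1=p$). In particular $\kappa^*\zeta$ factors through a map $Q\to S^p$. Any such map is null-homotopic by \eqref{eq:serre}, because $p<2m+1$ and $2n-2<3p-3$. For the same reason, the factor $\psi_s^{-1}$ in the definition of $b$ contributes nothing. We conclude that $Db=\kappa^*[\xi,\zeta]$.

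Now $\xi$ depends only on the coordinates in $S^w\times S$, and $\zeta$ only on those in $P^2\wedge S^{m+1}$. So $[\xi,\zeta]$ is the collapse onto $S^{2j-1}\wedge P^p$, followed by the pinch map and by the Samelson product $\langle\xi,\eta\rangle$. The collapse $S^w_+\wedge S^{2m}\to S^w_+\wedge V^+$ has degree one on the top cell. Therefore
\[
Db=\pm\langle\xi,\eta\rangle\in[P^{2n-2},U(n-1)]=\pi_{2n-2}(U(n-1))/p.
\]
By Bott's theorem \cite{bott}, $\pi_{2n-2}(U(n-1))$ is cyclic of order $(n-1)!$, and for $i+j=n$ the Samelson product of generators of $\pi_{2j-1}$ and $\pi_{2i-1}$ is $(i-1)!\,(j-1)!$ times a generator. Since $i,j<p\leq n-1$, our class is nonzero modulo $p$. \qed

Apply Lemma \ref{th:trade} to $b$ a total of $w/2$ times. The outcome is a family $P^2\to\Aut_c(\R^{2n-4})$ whose derivative is essential in $U(n-1)$. Such a family consists of a loop $a$ and a based null-homotopy $(h_s)$ of the iterated loop $a^{(p)}_y=a_{py}$. The class $Da\in\pi_{2n-3}(U(n-1))=\Z$ is killed by $p$, so we can choose a null-homotopy $\nu$ of $Da$. Its $p$-fold repetition $\nu^{(p)}$ is a null-homotopy of $Da^{(p)}$. In these terms we have proved:

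\begin{cor}\label{th:local}
The difference between the two null-homotopies $Dh$ and $\nu^{(p)}$ of $Da^{(p)}$ is a class $\beta\in\pi_{2n-2}(U(n-1))$ which is not divisible by $p$. \qed
\end{cor}

After a rescaling and a translation, we may assume that $a$ and $h$ are supported in $(0,1)^{2n-4}\subset T^{2n-4}$, and that the function $K$ in the definition of $a^\sharp$ satisfies $|K|<1$.

\section{Automorphisms of the cylinder}

\subsection{The alternative}

Let $N$ be either $n-1$ or $n$. We use coordinates $z\in T^{2n-4}$ and $(y,\theta)\in T^2$ on $T^{2N}$, together with a last pair $(u,u')\in T^2$ if $N=n$. In that case $e=\partial_{u'}$. Let
\[
Z=Y\times\R,\qquad Y=T^{2N-1},
\]
be the cover on which $\theta$ is real-valued. Let $\phi\in\Aut(Z)$ be $a^\sharp$ if $N=n-1$, and $a^\sharp\times\id$ if $N=n$.

The suspension of a torus is a wedge of spheres. Hence, for any double loop space $E$,
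\begin{equation}\label{eq:split}
[Y,E]=\bigoplus_I\pi_{|I|}(E),
\end{equation}
where $I$ runs over the subsets of the set of coordinates of $Y$. The $I$-th summand is obtained by projecting onto the corresponding subtorus and collapsing onto its top cell. Let $I_0$ consist of the $z$-coordinates and $y$, and let $Y_0=T^{2n-3}\subset Y$ be its subtorus. Take $E=\Omega F$. For a loop $\lambda$ in $\Map(Y,F)$ based at the constant map, let
\[
\mu(\lambda)\in\pi_{2n-2}(F)/p\cong\Z/p
\]
be the reduction of its $I_0$-component. This depends only on the restriction of $\lambda$ to $Y_0$.

Let $\GG\subset\pi_0(\Aut_c(Z))$ be the subgroup of classes which are homotopic to the identity with compact support. If $c$ represents an element of $\GG$, then $\delta c$ is a loop in $\Map(Y,F)$ with parameter $\theta$, and we set $\mu(c)=\mu(\delta c)$. This is a homomorphism $\GG\to\Z/p$, since the supports of two automorphisms can be separated by a translation in $\theta$.

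By a \emph{similitude} we mean a conformally symplectic diagonal linear map $\sigma$ of $\R^{2N}$ with positive entries, such that the entries belonging to the coordinates of $Y$ are integers. It defines a finite covering $Z\to Z$. Write $\sigma_I$ for the product of the entries belonging to $I$. Pullback by $\sigma$ multiplies the $I$-th summand of \eqref{eq:split} by $\sigma_I$.

Isotopies starting at the identity, and elements $c\in \GG$, can be lifted through $\sigma$. We denote the lift by $\sigma^*c$; on $\R^{2N}$ it is $\sigma^{-1}c\sigma$. The map $\delta(\sigma^*c)$ differs from $\delta c\circ\sigma$ by a self-map of $F$, namely conjugation by $\sigma$ together with a rescaling of the paths. This self-map is deformed to the identity by joining $\sigma$ to $1$ through positive, conformally symplectic diagonal matrices. Hence
\begin{equation}\label{eq:weight}
\mu(\sigma^*c)=\sigma_{I_0}\,\mu(c).
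\end{equation}

\begin{prop}\label{th:alternative}
If $\phi$ is isotopic to the identity in $\Aut(Z)$, then there is a $c\in\GG$ with $\mu(c)\neq0$.
\end{prop}

\proof Let $(k_s)$ be a symplectic isotopy from the identity to $\phi$. After composing it with a loop of translations, we may assume that its lift to $\R^{2N}$ ends at the obvious lift of $\phi$. Let $\sigma$ be the similitude which takes $(y,\theta)$ to $(py,\theta/p)$ and fixes the other coordinates. Then $\sigma^*k_s$ is an isotopy from the identity to $(a^{(p)})^\sharp$; here and below we suppress the factor $\id$ when $N=n$. Follow it by the isotopy $h_s^\sharp$, which leads back to the identity. The result is a loop $\ell$ in $\Aut(Z)$ which lifts to a loop in $\Aut(\R^{2N})$.

We restrict $\delta\ell$ to $Y_0\times\{0\}$; any other level of $\theta$ would give a homotopic loop. Use (S2) to identify $\delta\phi$ with $Da$, and $\delta h_s^\sharp$ with $Dh_s$. The path $\delta k_s$, followed by $\nu$, is a loop $\lambda$ in $\Map(Y_0,F)$. The loop $\delta\ell$ consists of the pullback of $\delta k_s$ by $\sigma$, followed by $Dh_s$. Insert $\nu^{(p)}$ and its reverse between these two paths. This exhibits $\delta\ell$ as the sum of $\sigma^*\lambda$ and of the class $\pm\beta$ from Corollary \ref{th:local}. Thus
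\[
\mu(\delta\ell)=p\,\mu(\lambda)\pm\beta\neq0\in\Z/p.
\]
Let $f_t\in H^1(Z;\R)$ be the class of the closed one-form which generates $\ell$ at time $t$. The flux $\int_0^1f_t\,dt$ vanishes: since $\ell$ lifts to a loop on $\R^{2N}$, the tori which it sweeps out are homotopic to degenerate ones. Every class in $H^1(Z;\R)$ is the flux of a constant vector field. We can therefore make $\ell$ Hamiltonian by following it with a loop of translations which is closed in $\R^{2N}$. This does not affect $\delta\ell$.

Put $c=\chi(\ell)$, cutting off in $\theta$. It has a lift to $\R^{2N}$ which is the identity for $|\theta|$ large, so linear interpolation shows that $c\in\GG$. By Lemma \ref{th:square}, applied to $\delta$, we have $\mu(c)=\mu(\delta\ell)$. \qed

\subsection{Removing the smooth obstructions}

We know nothing about the isotopy $(k_s)$, so $c$ may be nontrivial as a diffeomorphism. To correct this we use the classical description of the mapping class groups of high-dimensional tori; compare \cite[Section 4]{hatcher}.

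A compactly supported diffeomorphism of $Y\times\R$ which is homotopic to the identity with compact support determines a homotopy smoothing of $Y\times D^2$ relative to the boundary. Such smoothings are classified by $[Y,\Omega^2(\Top/O)]$; see \cite[Chapter 15A]{wall} and \cite[Essay V]{ks}. This gives a homomorphism
\[
\sm=(\sm_I):\GG\longrightarrow\bigoplus_I\pi_{|I|+2}(\Top/O)
\]
into a finite group. It is natural for finite coverings, so that
\begin{equation}\label{eq:sm}
\sm_I(\sigma^*c)=\sigma_I\,\sm_I(c).
\end{equation}
If $\sm(c)=0$, then $c$ is concordant to the identity. In that case $c^2$ is trivial in $\pi_0(\Diff_c(Z))$, because $\pi_0\,C(Y\times[0,1])$ has exponent two \cite{hw,hatcher}.

\begin{prop}\label{th:smooth}
Assume that
\begin{equation}\label{eq:condition}
\pi_{2n-1}(\Top/O)\text{ and }\pi_{2n-2p+1}(\Top/O)\text{ have order prime to }p.
\end{equation}
If $\mu:\GG\to\Z/p$ is nonzero, then there is a $c\in\GG$ with $\mu(c)\neq0$ which is trivial in $\pi_0(\Diff_c(Z))$.
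\end{prop}

\proof Call $I$ \emph{removable} if there is a similitude with $\sigma_I\not\equiv\sigma_{I_0}\bmod p$. Given such a $\sigma$, replace $c$ by $(\sigma^*c)\,c^{-\sigma_I}$. By \eqref{eq:weight} and \eqref{eq:sm}, this multiplies $\mu(c)$ by a unit, kills $\sm_I(c)$, and multiplies each other component of $\sm(c)$ by an integer. Starting with any $c$ for which $\mu(c)\neq0$, we can thus kill all the removable components, one after the other.

Apart from $y$, the coordinates of $Y$ come in conjugate pairs. The two entries of $\sigma$ in each pair must have the same product $t$, the conformal factor. The entry of $y$ is unconstrained, since it can be compensated by that of $\theta$. There are three cases.

(i) If $y\notin I$, give $y$ the entry $2$ and all other coordinates of $Y$ the entry $1$. Then $\sigma_I=1$ and $\sigma_{I_0}=2$, so $I$ is removable.

(ii) If $I$ contains exactly one coordinate from some pair, take $t=2$ and give $y$ the entry $1$. Exchanging the two entries of that pair changes $\sigma_I$, which is a power of two, by a factor of two. It leaves $\sigma_{I_0}$ unchanged. One of these two similitudes shows that $I$ is removable.

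(iii) Otherwise $I$ consists of $y$ and $l$ complete pairs, with $0\leq l\leq n-1$. Give $y$ the entry $1$, and let $t$ be a primitive root modulo $p$. Then $\sigma_I=t^l$ and $\sigma_{I_0}=t^{n-2}$. So $I$ is removable unless $l\equiv n-2\bmod(p-1)$, which by \eqref{eq:range} means $l=n-2$ or $l=n-p-1$.

In the two exceptional cases $|I|+2=2l+3$ equals $2n-1$ or $2n-2p+1$. By \eqref{eq:condition}, what remains of $\sm(c)$ has order prime to $p$. Hence some power of $c$, with exponent prime to $p$, is smoothly trivial. \qed

\section{Exotic tori}

Call $n$ \emph{admissible} if there is a prime $p$ satisfying \eqref{eq:range} and \eqref{eq:condition}.

\begin{lemma}\label{th:admissible}
Every sufficiently large odd $n$ is admissible. So is $n=p+1$ for every prime $p\equiv7\bmod8$ with $p\geq23$; in particular, $n=24$ is admissible.
\end{lemma}

\proof By the prime number theorem for arithmetic progressions, \eqref{eq:range} can be satisfied for every sufficiently large $n$. For $q\geq5$, $\pi_q(\Top/O)$ is the group $\Theta_q$ of homotopy spheres, and $\Theta_q/bP_{q+1}$ embeds into the cokernel of the $J$-homomorphism \cite{km}. That cokernel has no $p$-torsion below degree $2p(p-1)-2$ \cite{toda}. Moreover $bP_{q+1}$ has order at most two unless $q\equiv3\bmod4$. Hence
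\begin{equation}\label{eq:theta}
\Theta_q\text{ has order prime to $p$, if }5\leq q\leq 3p\text{ and }q\not\equiv3\bmod4.
\end{equation}
For odd $n$, both degrees in \eqref{eq:condition} are congruent to $1$ modulo $4$, so the condition holds.

For $n=p+1$ we have $\pi_3(\Top/O)=\Z/2$, and it remains to consider $bP_{2p+2}$. Its order is prime to $p$ by \eqref{eq:bp}, because $2^p-1\equiv1$ and, by Kummer's congruence, $B_{p+1}/(p+1)\equiv B_2/2=1/12$ modulo $p$. \qed

\begin{theorem}\label{th:isotopy}
Let $n$ be admissible, and let $N=n-1$ or $N=n$. Then $(T^{2N},\omega_0)$ has a symplectic automorphism which is isotopic to the identity smoothly, but not symplectically. In particular, this holds for all sufficiently large $N$.
\end{theorem}

\begin{theorem}\label{th:forms}
Let $n$ be admissible. Then $T^{2n}$, with its usual smooth structure, carries a symplectic form which is cohomologous to $\omega_0$ and is not diffeomorphic to any linear form.
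\end{theorem}

\proof[Proof of both theorems] We distinguish two cases.

\emph{Case 1: $\phi$ is not isotopic to the identity in $\Aut(Z)$.} Since $\phi$ commutes with translations in $\theta$, it descends to an automorphism of $T^{2N}$. That automorphism is not symplectically isotopic to the identity, for an isotopy would lift to $Z$ and end at $\phi$ up to a translation.

The class of $a^\flat$ in $\pi_0(\Diff_c((0,1)^{2n-3}))\cong\Theta_{2n-2}$ is killed by $p$, as $h_s^\flat$ shows. By \eqref{eq:theta} it vanishes. Together with (S1), this gives a smooth isotopy from the identity to $\phi$ on $T^{2N}$, and Theorem \ref{th:isotopy} follows. The isotopy changes $\theta$ by less than $1$, and it fixes the coordinate circles through the origin, so loops sweep out zero area. For $N=n$ we can therefore apply Lemma \ref{th:quotient} with $r=\theta$, which gives Theorem \ref{th:forms}.

\emph{Case 2: $\phi$ is isotopic to the identity in $\Aut(Z)$.} Propositions \ref{th:alternative} and \ref{th:smooth} provide $c\in\Aut_c(Z)$ with $\mu(c)\neq0$, and a compactly supported smooth isotopy from the identity to $c$. Lift both through the similitude given by multiplication with a large integer prime to $p$. We still have $\mu(c)\neq0$. In addition, the isotopy is now supported in $\{|\theta|<1/2\}$ and moves points by less than $1$. We can then regard $c$ as a smoothly trivial symplectic automorphism of $T^{2N}$.

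The restriction of $\delta c$ to the torus
\[
T^{2n-2}=Y_0\times S^1\subset T^{2N},
\]
with coordinates $(z,y,\theta)$, is not null-homotopic. Otherwise the corresponding loop in $\Map(Y_0,F)$ would be contractible, and $\mu(c)$ would vanish. Hence $c$ is not symplectically isotopic to the identity, which proves Theorem \ref{th:isotopy}.

Now let $N=n$, and let $Z'\to T^{2n}$ be the cyclic cover on which $u$ is real-valued. The coordinate $u'$ is still periodic on $Z'$, so $\delta$ is defined there and its homotopy class is invariant under isotopies in $\Aut(Z')$. The torus $T^{2n-2}$ lifts to $Z'$. It follows that the lift of $c$ is not isotopic to the identity in $\Aut(Z')$.

Our smooth isotopy fixes $\{\theta=1/2\}$, so among the coordinate circles only the $\theta$-circle can sweep out nonzero area. We cancel that area by following the isotopy with translations in $y$. This changes neither $\delta c$ nor the displacement in $u$. Lemma \ref{th:quotient}, with $r=u$, completes the proof. \qed

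\begin{cor}
For admissible $n$, there is a symplectic form on $T^{2n}$ whose universal cover is symplectically isomorphic to $(\R^{2n},\omega_0)$, but which is not K\"ahler for any complex structure.
\end{cor}

\proof The first property is clear from the construction in Lemma \ref{th:quotient}. Suppose that the form is K\"ahler. The Albanese map is then a homotopy equivalence onto a complex torus. It is finite, since the K\"ahler class is pulled back from the target, and it has degree one. Hence it is biholomorphic. On a complex torus every K\"ahler form is cohomologous to a linear K\"ahler form, and is diffeomorphic to it by Moser's argument. This contradicts Theorem \ref{th:forms}. \qed

\begin{remarks}
(a) I do not know whether every sufficiently large even $n$ is admissible. Condition \eqref{eq:condition} was used only to make $c$ smoothly trivial. Without it, the quotient in Lemma \ref{th:quotient} is still a closed aspherical symplectic manifold with fundamental group $\Z^{2n}$, and is not a linear torus. Such a manifold is homeomorphic to $T^{2n}$ \cite[Essay V]{ks}. So for every sufficiently large $n$ there is a non-linear symplectic manifold homeomorphic to $T^{2n}$.

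(b) The argument does not decide whether our forms are deformation equivalent to linear ones. It also says nothing about $T^4$, since it depends throughout on high-dimensional differential topology.
\end{remarks}

\end{document}
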